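# Large time motion of rigid bodies of arbitrary shape in 2D viscous fluids

Claude

*Autonomous unpublished manuscript*

**Abstract.** For rigid bodies of arbitrary shape and mass moving freely in a two dimensional Navier–Stokes fluid, we determine the trajectories as $t\to\infty$ for localized initial data of any size. If the circulation at infinity vanishes, the orientations converge and each body is located at $\mathcal M\log t/8\pi+\text{const}+o(1)$, where $\mathcal M$ is the total impulse. The bodies then escape to infinity if and only if $\mathcal M\neq0$. If the circulation does not vanish, they remain in a bounded region and revolve forever around the centre of vorticity.

## 1 Introduction

We study $N$ rigid bodies $S_j(t)=h_j(t)+e^{i\theta_j(t)}S_j^0$ in a fluid of unit density and viscosity which fills the rest of $\mathbb R^2=\mathbb C$:
$$
\begin{gathered}
\partial_tu+u\cdot\nabla u=\operatorname{div}\Sigma,\quad \operatorname{div}u=0,\quad \Sigma=2\mathbb Du-pI\quad\text{in the fluid},\\
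u=h_j'+\theta_j'(x-h_j)^\perp\quad\text{on }S_j(t),\\
m_jh_j''=\int_{\partial S_j}\Sigma n,\qquad J_j\theta_j''=\int_{\partial S_j}(x-h_j)^\perp\cdot\Sigma n .
\end{gathered}\tag{1.1}
$$
Here $x^\perp=ix$, $\mathbb Du$ is the symmetric gradient, $n$ points into the fluid, and $u$ is continuous across $\partial S_j$. The problem is to decide whether a body eventually stops or travels to infinity. We show that the answer depends only on the circulation $\alpha$ and the impulse $\mathcal M$. In the time $\log t/8\pi$, all the bodies asymptotically follow the flow of the vector field $\alpha x^\perp+\mathcal M$.

We first fix the class of solutions. Each $S_j^0$ is the closure of a bounded domain. It carries a density which lies between two positive constants, with mass $m_j$, moment of inertia $J_j$ and centre of mass $0$. The bodies have disjoint interiors, and $\rho(x,t)$ is the density of the whole medium. It is convenient to start at time $t=1$. The Oseen vortex of circulation $\alpha$ is
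$$
W=\alpha\Theta,\qquad \Theta=\frac{x^\perp}{2\pi|x|^2}\big(1-e^{-|x|^2/4t}\big),\qquad \operatorname{curl}\Theta=G=\frac{e^{-|x|^2/4t}}{4\pi t}.\tag{1.2}
$$
We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and the inner product of $L^2(\mathbb R^2)$, and $\mathbb P$ for the Leray projection of the whole plane. A field $\varphi$ is called *rigid* on an open set if $\mathbb D\varphi=0$ there.

**Definition 1.1.** Let $h_j,\theta_j$ be locally Lipschitz. Let $u$ be solenoidal and satisfy the second line of (1.1), and let
$$v=u-W\in L^\infty_{\rm loc}([1,\infty);L^2)\cap L^2_{\rm loc}([1,\infty);H^1),\qquad v(1)\in L^2 .$$
We call $u$ an *energy solution* with circulation $\alpha$ if, for all $s<t$ in a set $\mathcal G\ni1$ of full measure,
$$
\Big[\langle\rho u-W,\psi\rangle\Big]_s^t=\int_s^t\Big\{\langle\rho u-W,\partial_t\psi\rangle+\langle\rho u\otimes u-W\otimes W-\nabla v,\nabla\psi\rangle\Big\},\tag{1.3}
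$$
$$
\Big[\frac12\int\rho|u-\varphi|^2\Big]_s^t+\int_s^t\Big\{\langle\nabla u,\nabla(u-\varphi)\rangle+\langle\rho(\partial_t+u\cdot\nabla)\varphi,u-\varphi\rangle\Big\}\le0 .\tag{1.4}
$$
Here $\psi$ and $\varphi$ are arbitrary solenoidal fields which are rigid near each body, with $\psi$ and $\varphi-W$ in $W^{1,\infty}(s,t;L^2)\cap L^\infty(s,t;H^1\cap W^{1,\infty})$.

These relations result from multiplying (1.1) by $\psi$ and by $u-\varphi$. By (1.3) and $\partial_t\rho+\operatorname{div}(\rho u)=0$, the left side of (1.4) does not depend on $\varphi$. For $\alpha=0$ we may take $\varphi=0$, and (1.4) is the usual strong energy inequality. Pointwise statements in time will always refer to $t\in\mathcal G$.

For one homogeneous, simply connected body with smooth boundary, every compatible datum in $H^1$ generates a unique global strong solution (Cumsille–Takahashi [CT]). This is an energy solution with $\alpha=0$. In the Appendix we deduce existence for every $\alpha$.

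Localization of the data is measured by the free heat flow. For $\mathcal M\in\mathbb R^2$ put
$$
v^0(t)=e^{(t-1)\Delta}\mathbb P(\rho u-W)(1),\qquad U(t)=e^{t\Delta}\mathbb P(\mathcal M\delta_0)=-\mathcal M^\perp\cdot\nabla\Theta(t),\tag{1.5}
$$
and consider the condition
$$
\|v^0(t)-U(t)\|=O(t^{-\nu}),\qquad 0<\nu<1.\tag{1.6}
$$
Since $\|U(t)\|=c|\mathcal M|t^{-1/2}$, this condition determines $\mathcal M$ when $\nu>1/2$, and we then call $\mathcal M$ the *impulse*. Our main result follows, with $\tau=\log t/8\pi$.

**Theorem 1.2.** *Let $u$ be an energy solution with circulation $\alpha\in\mathbb R$.*

1. *We have $\|u(t)-W(t)\|\to0$ as $t\to\infty$.*
2. *Suppose (1.6). Then $\|u(t)-W(t)-U(t)\|=O(t^{-\nu})$.*
3. *Suppose (1.6) with $\nu>1/2$, and let $\alpha=0$. Then there are $c_j\in\mathbb R^2$ and $\vartheta_j\in\mathbb R$ such that*
$$|h_j(t)-\tau\mathcal M-c_j|+|\theta_j(t)-\vartheta_j|=O\big(t^{1/2-\nu}\sqrt{\log t}\big).$$
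4. *Suppose (1.6) with $\nu>1/2$, and let $\alpha\ne0$ and $x_*=\mathcal M^\perp/\alpha$. Then there are $c_j\in\mathbb R^2$ and $\vartheta_j\in\mathbb R$ such that*
$$|h_j(t)-x_*-e^{i\alpha\tau}c_j|+|\theta_j(t)-\alpha\tau-\vartheta_j|=O\big(t^{1/2-\nu}\sqrt{\log t}\big).$$
5. *Suppose (1.6) with $\nu>3/4$. Then*
$$
r_j(t):=\Big|h_j'-\frac{\alpha h_j^\perp+\mathcal M}{8\pi t}\Big|+\Big|\theta_j'-\frac{\alpha}{8\pi t}\Big|=O\big(t^{-\nu-1/4}\sqrt{\log t}\big)=o(t^{-1}).
$$

**Remark 1.3.** The theorem requires no smallness, no regularity of $\partial S_j$ and no lower bound for the distances between the bodies. For $N\ge2$ it describes every energy solution, but we do not construct such solutions here.

Condition (1.6) is easy to verify.

**Lemma 1.4.**

1. *If $v(1)\in L^q$ with $1<q<2$, then (1.6) holds with $\mathcal M=0$ and $\nu=1/q-1/2$.*
2. *If $(1+|x|)v(1)\in L^1$, it holds for all $\nu<1$ with $\mathcal M=\int(\rho-1)u\,dx\big|_{t=1}$.*
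3. *If $|x|^2\operatorname{curl}u(1)$ is integrable near infinity, it holds for all $\nu<1$ with $\mathcal M=-\langle\operatorname{curl}(\rho u)(1),x^\perp\rangle$.*

For one homogeneous body and a compactly supported initial velocity, $\mathcal M=(m_1-|S_1^0|)h_1'(1)$. The body thus remains in a bounded region exactly when it has the density of the fluid or $h_1'(1)=0$. In case (3) of the lemma, $x_*$ is the centre of the vorticity $\operatorname{curl}(\rho u)(1)$.

The previous results on this problem depend on the dimension and on the shape of the body.

1. For simplified models without pressure, the body can escape in dimensions one and two (Vázquez–Zuazua [VZ], Munnier–Zuazua [MZ]).
2. For one *disk* in the plane, Ervedoza, Hillairet and Lacave [EHL] found the law $h'\sim\mathcal M/8\pi t$ for the *linearized* equations. For the nonlinear equations with small data in $L^2\cap L^q$, $1<q<2$, they proved $h'=O(t^{-1/q})$.
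3. Ferriere and Hillairet [FH] extended these decay estimates for the disk to large data, and proved a local stability theorem for the Oseen vortex.
4. In three dimensions and for small data, a ball comes to rest at a finite distance (Ervedoza–Maity–Tucsnak [EMT]). So does a body of arbitrary shape (Maity–Tucsnak [MT]; see also Galdi [Ga]).

The nonlinear rates in (2) and (3) are not integrable in time. To our knowledge, the nonlinear trajectory was therefore unknown in the plane even for a disk and small data, and decay rates were unknown for other shapes. Theorem 1.2 settles both questions.

The method also applies to large data in three dimensions. There Definition 1.1 is read with $W=0$ and with angular velocities $\omega_j\in\mathbb R^3$. We do not discuss existence in this case.

**Theorem 1.5.** *An energy solution in $\mathbb R^3$ with $u(1)\in L^1$ satisfies $\|u(t)\|=O(t^{-3/4})$ and $\int_t^\infty(|h_j'|+|\omega_j|)\,ds=O(t^{-1/4})$.*

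Our picture of the bodies as point sources is suggested by Yajima's analysis [Y, §4] of wave operators for $N$ point interactions in the plane. There the perturbation is represented by sources of free waves at the centres $y_j$. At a threshold resonance, the singular part of their strength carries a projection which annihilates constants. This permits replacing $e^{iy_j\xi}$ by differences $e^{iy_j\xi}-e^{iy_k\xi}$. Taylor's formula then gives a factor $|\xi|$ for each vanishing moment, and the outcome is decided by a term of finite rank.

On the scale $\sqrt t$ our bodies are moving point interactions. They are of resonant type, because every constant field is a bounded solution. We therefore never pass to the frame of a body, where rotation creates the unbounded coefficient $\theta'x^\perp\cdot\nabla$. We keep the free heat flow, and subtract from the test fields that part of their Taylor polynomials which the constraint forces annihilate. Cancellation of constants gives Lemma 2.2, cancellation of rotations gives (4.7), and the remaining term of finite rank is $U$. This mechanism resembles that of [Y]; no theorem on wave operators is needed.

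We also borrow the iteration over nested scales of Feireisl, Roy and Zarnescu [FRZ], the Fourier splitting of Schonbek [Sc] and Wiegner [Wi], the logarithmic energy estimate of Gallay and Maekawa [GM1], and the rescaling argument of Carpio [Ca].

Section 2 proves Lemma 1.4 and reduces the bodies to point sources. Section 3 concerns the plane without bodies. The theorems are proved in Section 4.

## 2 Bodies as point interactions

We write $f\lesssim g$ for $f\le Cg$ with $C$ independent of time and of frequency parameters. We put $L=1+\log t$ and $d_t(x)=|x|+\sqrt t$, and denote by $P_\lambda$ the Fourier projection onto $|\xi|\le\lambda$. From (1.2),
$$
|\nabla^k\partial_t^lW|+d_t|\nabla^k\partial_t^lU|\lesssim d_t^{-1-k-2l}.\tag{2.1}
$$
Both $W$ and $U$ solve the heat equation. Since $\Theta\cdot\nabla\Theta$ and its derivatives are gradients,
$$
\mathbb P\operatorname{div}(W\otimes W)=\mathbb P\operatorname{div}(W\otimes U+U\otimes W)=0.\tag{2.2}
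$$

Fix $r_*$ such that all $S_j^0$ lie in the open disk $D(0,r_*)$. Set
$$\mathcal N=\bigcup_jD(h_j,2\cdot5^Nr_*),\qquad |f|_t=\|f\|_{L^2(\mathcal N)}\ \text{ for }h=h(t).$$
Then $|h_j'|+|\theta_j'|\lesssim|u|_t$. Schwarz's inequality in Fourier space with the weight $|\xi|^2+1/t$, together with $\|(1-P_1)f\|\le\|\nabla f\|$, gives
$$
\|P_1f\|_\infty+|f|_t\lesssim L^{1/2}\big(\|\nabla f\|+t^{-1/2}\|f\|\big).\tag{2.3}
$$

### 2.1 Proof of Lemma 1.4

Let $f=(\rho u-W)(1)$, which differs from $v(1)$ by a bounded field of compact support. Statement (1) is the $L^q$–$L^2$ estimate for the heat equation. For the other two statements it suffices, by Plancherel's theorem, to show
$$\xi^\perp\cdot\hat f(\xi)=\xi^\perp\cdot\mathcal M+O(|\xi|^2)\quad(\xi\to0),\qquad \hat f(\xi)=\int e^{-ix\xi}f\,dx .$$

In case (2), $\hat f$ is Lipschitz. Also $\hat f(0)=\mathcal M$, because the integrable solenoidal field $v(1)$ has mean zero.

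In case (3), $\operatorname{curl}f$ is the sum of a compactly supported distribution and an integrable function with finite second moment. Its Fourier transform $i\xi^\perp\cdot\hat f$ is thus of class $C^2$. It vanishes at $0$ since $\hat f\in L^2$, and its linear part is $i\xi^\perp\cdot\mathcal M$. ∎

### 2.2 Cancellation of rigid fields

**Lemma 2.1.** *For $h=(h_1,\dots,h_N)$ there is a linear operator $B=B_h$ on smooth solenoidal fields with the following properties. The field $B\varphi$ is smooth, solenoidal and supported in $\mathcal N$, and $\varphi+B\varphi$ is rigid on each $D(h_j,r_*)$. Uniformly in $h$,*
$$
\|B\varphi\|_{C^2}+\|\nabla_hB\varphi\|_{C^1}\lesssim\|\mathbb D\varphi\|_{C^1(\mathcal N)}.\tag{2.4}
$$

*Proof.* We work in dimension $d=2$ or $3$ and begin with one centre $x_0$ and a radius $r$. Let $\zeta=x-x_0$, let $A$ be the antisymmetric part of the Jacobian matrix of $\varphi$ at $x_0$, and put
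$$
f=\varphi-\varphi(x_0)-A\zeta,\qquad
\Psi_{ik}=\int_0^1s^{d-2}\big(f_i(x_0+s\zeta)\zeta_k-f_k(x_0+s\zeta)\zeta_i\big)ds .
$$
The matrix $\Psi$ is antisymmetric, and $\sum_k\partial_k\Psi_{ik}=\int_0^1\partial_s\big(s^{d-1}f_i(x_0+s\zeta)\big)ds=f_i$. Take a smooth $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. With $\chi_0=\chi(|\zeta|/r)$ define
$$E\varphi=\varphi-\operatorname{div}(\chi_0\Psi)=\varphi-\chi_0f-\Psi\nabla\chi_0 .$$
This field is solenoidal, rigid on $D(x_0,r)$ and equal to $\varphi$ outside $D(x_0,2r)$. If $\varphi$ is rigid on $D(x_0,2r)$, then $E\varphi=\varphi$.

We have $f(x_0)=0$ and $\nabla f(x_0)=\mathbb D\varphi(x_0)$. Moreover $\nabla_{x_0}f=-\mathbb D\varphi(x_0)-(\nabla_{x_0}A)\zeta$. The second derivatives of $\varphi$ are linear combinations of first derivatives of $\mathbb D\varphi$. Taylor's formula therefore gives
$$\|E\varphi-\varphi\|_{C^2}+\|\nabla_{x_0}E\varphi\|_{C^1}\lesssim\|\mathbb D\varphi\|_{C^1(D(x_0,2r))},\qquad\|E\varphi\|_{C^1}\lesssim\|\varphi\|_{C^1}.$$

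Following [FRZ], let $E_k$ correspond to $x_0=h_k$ and $r=5^{N-k}r_*$, and put $B=E_N\cdots E_1-1$. The last two bounds imply (2.4).

We claim that $E_k\cdots E_1\varphi$ is rigid on $D(h_j,5^{N-k}r_*)$ for all $j\le k$. Assume this for $k-1$, and let $r=5^{N-k}r_*$. If $|h_k-h_j|\le3r$ for some $j<k$, then $D(h_k,2r)\subset D(h_j,5r)$ and $E_k$ changes nothing. Otherwise $E_k$ changes nothing on the disks $D(h_j,r)$, $j<k$. This proves the claim, and the case $k=N$ finishes the proof. ∎

From now on $B=B_{h(t)}$.

### 2.3 Low frequency representation

Extend $v$ by zero to $0<t<1$. Define
$$
\mathcal Tf(t)=\int_0^te^{(t-s)\Delta}\mathbb P\operatorname{div}(W\otimes f+f\otimes W)\,ds,\qquad
\mathcal Qf(t)=\int_0^te^{(t-s)\Delta}\mathbb P\operatorname{div}(f\otimes f)\,ds,
$$
and put
$$
z=v^0-\mathcal Tv-\mathcal Qv,\qquad \mathcal A(f)=f\otimes f+W\otimes f+f\otimes W.\tag{2.5}
$$
In the absence of bodies we would have $v=z$.

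**Lemma 2.2.** *Let $\beta(t)=|v|_t+t^{-1/2}$. For $0<\lambda\le1$,*
$$
\|P_\lambda(v-z)(t)\|\lesssim\lambda\beta(t)+\lambda^2\Big(1+\int_1^t\big(\|\nabla v\|+\beta^2+\lambda\beta\big)ds\Big).\tag{2.6}
$$

*Proof.* Let $\phi=P_\lambda\phi$ be solenoidal with $\|\phi\|=1$, and let $\varphi(s)=e^{(t-s)\Delta}\phi$. Then $\|\nabla^k\varphi\|_\infty\lesssim\lambda^{k+1}$. Since $|h'|\lesssim\beta$, (2.4) gives
$$\|B\varphi\|_{C^1}\lesssim\lambda^2,\qquad\|\partial_s(B\varphi)\|_\infty\lesssim\lambda^4+\lambda^2\beta .$$

Insert $\psi=\varphi+B\varphi$ in (1.3) and write $q=\rho u-W=v+(\rho-1)u$. We have $\langle v,\partial_s\varphi\rangle=\langle\nabla v,\nabla\varphi\rangle$ and $\rho u\otimes u-W\otimes W=\mathcal A(v)+(\rho-1)u\otimes u$. Hence
$$
\begin{aligned}
\langle(v-z)(t),\phi\rangle={}&-\langle(\rho-1)u(t),\phi\rangle-\Big[\langle q,B\varphi\rangle\Big]_1^t+\int_1^t\langle(\rho-1)u,\partial_s\varphi+u\cdot\nabla\varphi\rangle\,ds\\
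&+\int_1^t\Big\{\langle q,\partial_s(B\varphi)\rangle+\langle\rho u\otimes u-W\otimes W-\nabla v,\nabla B\varphi\rangle\Big\}ds .
\end{aligned}
$$
Every pairing on the right is an integral over $\mathcal N$, and $|u|_s+|q|_s+|W|_s\lesssim\beta(s)$. This gives (2.6). ∎

### 2.4 Relative energy

Let $Z$ be solenoidal on some time interval, with $Z-W$ of class $C^1$ with values in every $H^k$. We associate with it
$$
y=u-Z-BZ,\qquad F=\int\rho|y|^2,\qquad\mathcal R=\mathbb P(\partial_tZ+Z\cdot\nabla Z-\Delta Z),
$$
$$
a=\|\nabla Z\|_{C^1},\qquad b=\|\partial_tZ\|_{C^2}+a\|Z\|_{C^2},\qquad\sigma=\|\mathbb DZ\|_{C^1(\mathcal N)}\lesssim a .
$$
An inequality $F'\le g$ means that $F-\int g$ is nonincreasing on $\mathcal G$. Integrating factors and Gronwall's lemma apply to such inequalities.

**Lemma 2.3.** *With constants depending only on the bodies,*
$$
F'+\|\nabla y\|^2\le C\Big(\int|\nabla Z||y|^2+a|y|_t^2+b|y|_t+\sigma^2+\|\mathcal R\|\|y\|\Big),\tag{2.7}
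$$
$$
F'+\tfrac12\|\nabla y\|^2\le C\big((a+t^{-1})F+Lb^2+\sigma^2+\|\mathcal R\|\sqrt F\big).\tag{2.8}
$$

*Proof.* With $\varphi=Z+BZ$, inequality (1.4) reads
$$\tfrac12F'+\|\nabla y\|^2\le-\langle\mathcal R,y\rangle-\langle\rho\,y\cdot\nabla\varphi,y\rangle-\langle\nabla BZ,\nabla y\rangle-\langle e,y\rangle,$$
where $e=\rho(\partial_t\varphi+\varphi\cdot\nabla\varphi)-(\partial_tZ+Z\cdot\nabla Z)$ is supported in $\mathcal N$. By (2.4) and $|h'|\lesssim|y|_t+\|Z\|_{C^2}$, we have $|e|\lesssim b+a|y|_t$ and $|\nabla BZ|\lesssim\sigma\mathbf 1_{\mathcal N}$. This proves (2.7). Estimating $b|y|_t$ by (2.3) gives (2.8). ∎

## 3 Preliminaries for the proof of Theorem 1.2

### 3.1 Estimates of $\mathcal T$ and $\mathcal Q$

We use the quantities
$$
[f]_T=\Big(\frac1T\int_{T/2}^T\|f\|^2dt\Big)^{1/2},\qquad
\{f\}_T=\sup_{T/2\le t\le T}\|f\|+\Big(\int_{T/2}^T\|\nabla f\|^2dt\Big)^{1/2},
$$
and $\|f\|_{\nu,T}=\sup_{0<t\le T}t^\nu[f]_t$. High frequencies are controlled by
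$$
[(1-P_{\kappa/\sqrt T})f]_T\le\kappa^{-1}\{f\}_T.\tag{3.1}
$$

**Lemma 3.1.** *For $0\le\nu<1$,*
$$
\{\mathcal Tf\}_T\lesssim T^{-\nu}\|f\|_{\nu,T},\qquad
\{\mathcal Qf\}_T\lesssim\frac1T\int_0^T\|f\|^2ds+\{f\}_{T/2}^2+\{f\}_T^2 .
$$

*Proof.* For the part $s>T/4$ of the integrals, use the energy estimate for the heat equation, together with $\|W\otimes f\|\lesssim s^{-1/2}\|f\|$ and Ladyzhenskaya's inequality $\|f\otimes f\|\lesssim\|f\|\|\nabla f\|$.

For $s<T/4$ we use the standard bound $|\nabla^kK_t|\lesssim d_t^{-3-k}$ for the kernel $K_t$ of $e^{t\Delta}\mathbb P\operatorname{div}$. It gives $\|\nabla^kK_t\|\lesssim t^{-1-k/2}$, which suffices for $\mathcal Q$. Next choose $r>2$ such that $\gamma=1/2-1/r<1-\nu$, and let $r'$ be the dual exponent. Then
$$
\|W\otimes f(s)\|_{1/(1-\gamma)}\lesssim s^{-\gamma}\|f(s)\|,\qquad\|\nabla^kK_t\|_{r'}\lesssim t^{\gamma-1-k/2}.\tag{3.2}
$$
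By Young's inequality, the contribution to $\{\mathcal Tf\}_T$ is at most
$$CT^{\gamma-1}\int_0^{T/4}s^{-\gamma}\|f\|\,ds\lesssim T^{-\nu}\|f\|_{\nu,T}.\qquad∎$$

### 3.2 Results of Gallay and Wayne

We quote two results of [GW]. The first is stated in this form in [GGL, Theorem 1.1]. The second is [GM2, Proposition 2.4], rewritten in the original variables. In both, the velocity is obtained from the vorticity by the Biot–Savart law.

**Theorem 3.2 ([GW]).**

1. *Let $\omega\in C((0,\infty);L^1\cap L^\infty)$ be a mild solution of the vorticity equation in $\mathbb R^2$. If it is bounded in $L^1$ and $\omega(t)\rightharpoonup\alpha\delta_0$ as $t\to0$, then $\omega=\alpha G$.*
2. *Let $\mathcal S(t,s)$ be the solution operator of $\partial_t\eta+W\cdot\nabla\eta+\alpha f\cdot\nabla G=\Delta\eta$, where $\operatorname{curl}f=\eta$. Put $\|\eta\|_{(m),t}=t^{(1-m)/2}\|d_t^m\eta\|$. Then*
$$
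\|\mathcal S(t,s)\eta\|_{(m),t}\lesssim(s/t)^\mu\|\eta\|_{(m),s},\qquad0<s<t,\tag{3.3}
$$
*with $\mu=1/2$ if $m>2$ and $\int\eta=0$, and with $\mu=1$ if $m>3$, $\int\eta=0$ and $\int x\eta=0$.*

The projection $\eta\mapsto\eta-G\int\eta+\nabla G\cdot\int x\eta$ removes these moments and is bounded for every $m>2$. We may therefore interpolate between $m=5/2$ and $m$ slightly larger than $3$. Thus, for every $\mu<1$ there is $m\in(2,3)$ such that (3.3) holds whenever $\int\eta=0$ and $\int x\eta=0$.

### 3.3 A nonlinear uniqueness lemma

**Lemma 3.3.** *If $\sup_{T>0}\{f\}_T<\infty$ and $f+\mathcal Tf+\mathcal Qf=0$ on $(0,\infty)$, then $f=0$.*

*Proof.* The field $W+f$ solves the Navier–Stokes equations in the plane, with $f$ in the energy class. Classical two dimensional regularity and scaling give $\|\nabla^kf\|\lesssim t^{-k/2}$ for all $k$. In particular $\|W\|_4+\|f\|_4\lesssim t^{-1/4}$. The integral equation yields
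$$\|f(t)\|_{4/3}\lesssim\int_0^t\big((t-s)^{-3/4}+(t-s)^{-1/2}s^{-1/4}\big)ds\lesssim t^{1/4},$$
and hence $\|\mathcal A(f)\|_1\lesssim1$. The vorticity $\eta=\operatorname{curl}f$ satisfies
$$
\eta(t)=-\int_0^{t/2}\operatorname{curl}\operatorname{div}e^{(t-s)\Delta}\mathcal A(f)\,ds-\int_{t/2}^t\operatorname{div}e^{(t-s)\Delta}\big((W+f)\eta+\alpha Gf\big)ds.\tag{3.4}
$$
The first integral and the term containing $G$ are $O(t^{1/p-1})$ in $L^p$ for $p=1$ and $p=4/3$. Starting from $\|\eta\|\lesssim t^{-1/2}$, Hölder's inequality in the remaining term gives first $\|\eta\|_{4/3}\lesssim t^{-1/4}$ and then $\|\eta\|_1\lesssim1$.

It follows that $\alpha G+\eta$ is a mild solution in $C((0,\infty);L^1\cap L^\infty)$, bounded in $L^1$. It tends weakly to $\alpha\delta_0$ as $t\to0$, because $\|f(t)\|_{4/3}\to0$. Theorem 3.2 (1) shows that $\eta=0$. ∎

### 3.4 Inversion of $1+\mathcal T$

**Lemma 3.4.** *Let $0<\nu<1$. If $\|f\|_{\nu,T}<\infty$, then $\|f\|_{\nu,T}\le C\|f+\mathcal Tf\|_{\nu,T}$, where $C$ depends only on $\alpha$ and $\nu$.*

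*Proof.* **Step 1.** Suppose the estimate fails. Since $\mathcal T$ is causal and commutes with parabolic dilations, there are $f_n$ on $(0,1)$ with
$$\|f_n\|_{\nu,1}\le1,\qquad[f_n]_1\ge\tfrac12,\qquad\|f_n+\mathcal Tf_n\|_{\nu,1}\to0 .$$
We may assume that $f_n\rightharpoonup f$ in $L^2(\delta,1;L^2)$ for every $\delta>0$.

Then $\mathcal Tf_n\to\mathcal Tf$ strongly in each of these spaces. Indeed, the parts $s<\varepsilon$ and $t-s<\varepsilon$ of the integral are uniformly small as $\varepsilon\to0$, by (3.2) and Young's inequality. For fixed $\varepsilon$, the contribution of $f_n\mathbf 1_{|x|>R}$ is $O(1/R)$, by (2.1). What remains is a Hilbert–Schmidt operator in space-time.

Hence $f+\mathcal Tf=0$ and $[f]_1\ge1/2$. We shall show that $f=0$.

**Step 2.** Lemma 3.1 and parabolic smoothing give $\|f\|\lesssim t^{-\nu}$ and $\|\eta\|\lesssim t^{-\nu-1/2}$, where $\eta=\operatorname{curl}f$. We now use
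$$d_t(x)\le d_{t-s}(x-x')+d_s(x'),\qquad|W(s)|\lesssim d_s^{-1}.$$
For $1\le m<2$, take $r$ in (3.2) so close to $2$ that $(3-m)r'>2$. Then
$$
\|d_t^mf(t)\|\lesssim\int_0^t\Big((t-s)^{m/2+\gamma-1}s^{-\gamma-\nu}+(t-s)^{-1/2}\|d_s^{m-1}f(s)\|\Big)ds .
$$
Applying this first with $m=1$ and then with $1<m<2$, we get $\|d_t^mf\|\lesssim t^{m/2-\nu}$ for $0\le m<2$.

Formula (3.4) holds without its quadratic terms, and its kernels are Gaussian. Treat its first integral in the same way, using the weighted bounds for $f$ just obtained. In its second integral $d_s$ and $d_t$ are comparable. For $1\le m<3$ this gives
$$
\|d_t^m\eta(t)\|\lesssim t^{(m-1)/2-\nu}+\int_{t/2}^t(t-s)^{-1/2}\|d_s^{m-1}\eta(s)\|\,ds .
$$
Taking successively $m=1$, $m=2$ and $2<m<3$, we obtain $\|\eta(t)\|_{(m),t}\lesssim t^{-\nu}$ for $m<3$.

**Step 3.** By Step 2, $f$ and $(1+|x|)\eta$ are integrable. Since $f$ is solenoidal, $\int f=0$. Integration by parts then gives $\int\eta=0$ and $\int x\eta=0$. By uniqueness for the linear equation, $\eta(t)=\mathcal S(t,s)\eta(s)$. Choose $\mu\in(\nu,1)$ and a corresponding $m\in(2,3)$ in (3.3). Then
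$$\|\eta(t)\|_{(m),t}\lesssim(s/t)^\mu s^{-\nu}\to0\qquad(s\to0).$$
Thus $\eta=0$ and $f=0$, a contradiction. ∎

## 4 Proof of the theorems

### 4.1 Proof of statement (1)

**Step 1. Logarithmic bound.** As in [GM1], we compare $u$ with a vortex frozen at a later time: $Z=W(T_*)$ for $1\le t\le T_*$. By (2.1) and (2.2), $a+b+\sigma+\|\mathcal R\|\lesssim1/T_*$. Hence (2.7) gives
$$
F'+\|\nabla y\|^2\le C(1+F)/T_*.\tag{4.1}
$$
Plancherel's theorem gives $\|W(t)-W(T_*)\|^2\lesssim\log(T_*/t)$, so that
$$
\|y-v\|^2\lesssim1+\log(T_*/t),\qquad\|\nabla(y-v)\|^2\lesssim1/t.\tag{4.2}
$$
Gronwall's lemma on $[1,T_*]$, with $T_*$ arbitrary, now yields
$$\|v(t)\|^2+\int_1^t\|\nabla v\|^2ds\lesssim L .$$

By (2.3) it follows that $\int_1^t\beta^2\lesssim L^3$ and $\int_1^t\beta\lesssim t^{1/2}L^{3/2}$. For $1\le\kappa\le\sqrt t$, Lemma 2.2 therefore gives
$$
\|P_{\kappa/\sqrt t}(v-z)(t)\|\lesssim\kappa^3\Big(\frac{\|v(t)\|}{\sqrt t}+\frac{L^3}t+\frac1t\int_1^t\|\nabla v\|\,ds\Big)\lesssim\frac{\kappa^3L^3}{\sqrt t}.\tag{4.3}
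$$
We also have $\|P_\lambda\operatorname{div}\mathcal A(v)\|\lesssim\lambda^2\|v\|^2+\lambda s^{-1/2}\|v\|$ at time $s$. Consequently, if $\|v\|\le A$ on $[1,t]$ and $0<\kappa\le1$, then
$$
\|P_{\kappa/\sqrt t}\,v(t)\|\le C(\kappa^2A^2+\kappa A)+\epsilon(t).\tag{4.4}
$$
Here $\epsilon(t)=\|v^0(t)\|+CL^3/\sqrt t$ is bounded and tends to $0$.

**Step 2. Uniform bound.** Suppose that $n(t)=(\int\rho|v|^2)^{1/2}$ is unbounded. Then there are times $T$ for which $M=n(T)$ is arbitrarily large and $n\le M+1$ on $[1,T]$. By Step 1, $T\ge M$ when $M$ is large.

Take $T_*=MT$. On $[T/M,T]$, (4.2) gives $|\sqrt F-n|\le C\sqrt{\log M}$. For $s$ in this interval, (4.1) gives
$$F(T)+\int_s^T\|\nabla y\|^2dt\le F(s)+CM .$$
For large $M$ this has two consequences:
$$
n\ge M/2\ \text{ on }[T/M,T],\qquad\int_{T/M}^T\|\nabla y\|^2dt\le CM\sqrt{\log M}.\tag{4.5}
$$

Apply (4.4) with $A=CM$ and $\kappa^2=c_0/M$. If $c_0$ is a sufficiently small constant and $M$ is large, the first part of (4.5) shows that $\|P_{\kappa/\sqrt t}v\|\le\frac12\|v\|$ on $[T/M,T]$. On this interval we thus have
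$$\|\nabla v\|^2\ge\frac{\kappa^2}{2t}\|v\|^2\ge\frac{cM}t .$$
By (4.2) the same bound holds for $\|\nabla y\|^2$, with a smaller $c$. Integration gives $cM\log M\le CM\sqrt{\log M}$, which is false for large $M$.

Hence $\|v\|$ is bounded. For the rest of this subsection take $Z=W$. Then $\mathcal R=0$ and $\|y-v\|_{H^1}\lesssim1/t$, and (2.7) gives
$$
F'+\|\nabla y\|^2\le k(t):=C\Big(\int d_t^{-2}|v|^2dx+t^{-1}|v|_t^2+t^{-3/2}\Big).\tag{4.6}
$$
Since $k\lesssim1/t$, we conclude that $\sup_T\{v\}_T<\infty$.

**Step 3. Rescaling.** By Lemma 3.1, $\{z\}_T$ is bounded as well. Using (4.3) for low frequencies and (3.1) for high frequencies, we find $\limsup[v-z]_T\le C/\kappa$ for every $\kappa\ge1$. Thus $[v-z]_T\to0$.

For $T_n\to\infty$, put $v_n(x,t)=\sqrt{T_n}\,v(\sqrt{T_n}x,T_nt)$ and define $z_n$ likewise. On compact time intervals in $(0,\infty)$, the fields $z_n$ are bounded in $L^2H^1$, and $\partial_tz_n=\Delta z_n-\mathbb P\operatorname{div}\mathcal A(v_n)$ is bounded in $L^2H^{-1}$. By the Aubin–Lions lemma, a subsequence of $z_n$, and hence of $v_n$, converges in $L^2_{\rm loc}(\mathbb R^2\times(0,\infty))$ to some $f$ with $\sup_T\{f\}_T<\infty$.

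For a solenoidal Schwartz field $\phi$,
$$\langle z_n(t),\phi\rangle=o(1)+\int_0^t\langle\mathcal A(v_n),\nabla e^{(t-s)\Delta}\phi\rangle\,ds .$$
The integrand is $O(1+s^{-1/2})$, and the test field decays at spatial infinity. We may therefore pass to the limit, which gives $f+\mathcal Tf+\mathcal Qf=0$. By Lemma 3.3, $f=0$.

The sequence $T_n$ was arbitrary and $d_t^{-2}$ decays at infinity. Hence $\int_{T/2}^T\!\int d_t^{-2}|v|^2\,dx\,dt\to0$. Together with (2.3), this shows that $\int_{T/2}^Tk\,dt\to0$.

**Step 4. Fourier splitting.** Fix $0<\kappa\le1$. By (4.4),
$$\|\nabla y\|^2\ge\frac{\kappa^2}t\big(cF-C\kappa^2-o(1)\big).$$
Insert this in (4.6), multiply by $t^{c\kappa^2}$ and integrate. We obtain $\limsup F\le C\kappa^2$. Since $\kappa$ is arbitrary, $F\to0$. Using (4.6) once more, we get $\{v\}_T\to0$, which contains statement (1). ∎

### 4.2 Proof of statement (2)

Let $Z=W+U$ and $w=u-Z$, with $w$ extended by zero to $t<1$. Put
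$$X(T)=1+\sup_{t\le T}t^\nu\{w\}_t,\qquad\delta=\max(0,\tfrac12-\nu).$$
The function $X$ is finite and nondecreasing, and we must show that it is bounded. We know that $\{w\}_T\to0$. Note also that $\delta-1<-\nu$. Summation over dyadic intervals gives
$$\int_1^t\big(\|\nabla w\|+s^{-1/2}\|w\|\big)ds\lesssim X(t)t^\delta L .$$

**Step 1. Position of the bodies.** The velocity $h_j'$ is the average of $u$ over $S_j$ with respect to mass. By (2.1), $|h_j'-W(h_j,t)|\lesssim|w|_t+1/t$. Since $x\cdot W=0$, the same quantity bounds $d|h_j|/dt$.

Furthermore $\mathbb DW(0,t)=0$: at its centre the vortex is a rigid rotation, which $B$ annihilates. Since $|\nabla^2W|+|\nabla U|\lesssim t^{-3/2}$, we obtain
$$
H(t):=1+\max_j|h_j(t)|\lesssim L+\int_1^t|w|_s\,ds\lesssim X(t)t^\delta L^2,\qquad\sigma\lesssim H(t)t^{-3/2}.\tag{4.7}
$$

We also have $a\lesssim t^{-1}$ and $b\lesssim t^{-3/2}$. By (2.2), $\|\mathcal R\|\le\|U\cdot\nabla U\|\lesssim t^{-2}$. Thus (2.8) becomes
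$$F'+\tfrac12\|\nabla y\|^2\le CF/t+C(H^2+L)t^{-3}.$$
Integrate from $s\in[T/4,T/2]$ and average over $s$. As $\|y-w\|_{H^1}\lesssim\sigma$, the result is
$$
\{w\}_T\le C[w]_{T/2}+o(1)T^{-\nu}X(T)\qquad(T\to\infty).\tag{4.8}
$$

**Step 2. The integral equation.** By (2.2), $\mathcal Tv=\mathcal Tw$. Therefore
$$w+\mathcal Tw=(v^0-U)-\mathcal Qv+(v-z)\qquad(t\ge1).$$
Fix $\kappa\ge1$ and let $P=P_{\kappa/\sqrt T}$. By (3.1) and Lemma 3.1,
$$[(1-P)(w+\mathcal Tw)]_T\le C\kappa^{-1}T^{-\nu}X(T).$$

For the low frequencies we estimate the three terms on the right.

- The first is $O(T^{-\nu})$ by (1.6).
- For the second, $\{v\}_t^2\lesssim t^{-1}+\{w\}_t\,t^{-\nu}X(t)$. Since $\{w\}_t\to0$ and $\nu<1$, Lemma 3.1 gives $[\mathcal Qv]_T=o(1)T^{-\nu}X(T)$.
- For the third, the first inequality of (4.3) and $\|\nabla U\|\lesssim1/t$ give
$$[P(v-z)]_T\lesssim\kappa^3T^{\delta-1}(1+\log T)^3X(T)=o(1)T^{-\nu}X(T).$$

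Taking $\kappa$ large, we find for every $\varepsilon>0$ a constant $C_\varepsilon$ such that
$$\|w+\mathcal Tw\|_{\nu,T}\le C_\varepsilon+\varepsilon X(T)\qquad\text{for all }T .$$
For small $\varepsilon$, Lemma 3.4 and (4.8) now give $X(T)\le C+\frac12X(T)$. Hence
$$
\{w\}_T\lesssim T^{-\nu},\tag{4.9}
$$
and statement (2) follows. ∎

### 4.3 Proof of statements (3) and (4)

Let $\nu>1/2$. By (2.3), (4.9) and dyadic summation,
$$\int_t^\infty|w|_s\,ds\lesssim t^{1/2-\nu}L^{1/2}.$$
In particular $H\lesssim L$, by (4.7). Taylor's formula in (1.2) and (1.5) then gives
$$Z(x,t)=\frac{\alpha x^\perp+\mathcal M}{8\pi t}+O(L^3t^{-2})\qquad(x\in\mathcal N).$$
The field $u-(\alpha x^\perp+\mathcal M)/8\pi t$ is rigid on $S_j$, and its norm in $L^2(S_j)$ is comparable to $r_j$. Therefore
$$
r_j(t)\lesssim|w|_t+L^3t^{-2},\qquad\int_t^\infty r_j\,ds\lesssim t^{1/2-\nu}L^{1/2}.\tag{4.10}
$$

The derivative of $\theta_j-\alpha\tau$ is bounded in modulus by $r_j$. So is the derivative of $h_j-\tau\mathcal M$ when $\alpha=0$. When $\alpha\ne0$ we have $\alpha x^\perp+\mathcal M=i\alpha(x-x_*)$, and the same holds for $e^{-i\alpha\tau}(h_j-x_*)$. By (4.10), these functions converge at the asserted rate. ∎

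### 4.4 Proof of statement (5)

Let $t$ be large and put $\varepsilon=t^{-\nu-1/4}\le t^{-1}$. By (4.9) there is $t_0\in\mathcal G\cap[t-\sqrt t,t)$ with $\|\nabla w(t_0)\|\lesssim\varepsilon$. For $t_0\le s\le t$ set
$$g(s)=e^{(s-t_0)\Delta}P_1w(t_0),\qquad\ell=1+s-t_0\le1+\sqrt t .$$
By (2.3) and Schwarz's inequality in Fourier space,
$$\|g\|\lesssim t^{-\nu},\quad\|\nabla g\|\lesssim\varepsilon,\quad\|g\|_\infty\lesssim\varepsilon L^{1/2},\quad\|\nabla^kg\|_\infty\lesssim\varepsilon\ell^{-k/2}\quad(k\ge1).$$

Apply Lemma 2.3 on $[t_0,t]$ with $Z=W+U+g$. Using (4.7) and $H\lesssim L$, we have
$$a\lesssim t^{-1},\qquad\sigma\lesssim\varepsilon\ell^{-1/2},\qquad b\lesssim t^{-3/2}+\varepsilon\ell^{-1},$$
$$\|\mathcal R\|\lesssim t^{-2}+t^{-1/2}\|\nabla g\|+t^{-1}\|g\|\lesssim t^{-1/2}\varepsilon .$$
Moreover $y(t_0)=(1-P_1)w(t_0)-BZ(t_0)$, so that $F(t_0)\lesssim\varepsilon^2$.

Thus $\int_{t_0}^t(\sigma^2+Lb^2)\,ds\lesssim L\varepsilon^2$ and $\|\mathcal R\|\sqrt F\lesssim t^{-1/2}(F+\varepsilon^2)$. The interval has length at most $\sqrt t$, so (2.8) gives $F(t)\lesssim L\varepsilon^2$. Since $w=y+g+BZ$, we obtain $|w|_t\lesssim L^{1/2}\varepsilon$. Statement (5) follows from (4.10), and Theorem 1.2 is proved. ∎

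### 4.5 Proof of Theorem 1.5

Lemma 2.1 was proved in both dimensions. In the proof of Lemma 2.2 we now have $\|\nabla^k\varphi\|_\infty\lesssim\lambda^{k+3/2}$. We may take $\beta=|u|_t$, which is $\lesssim\min(\|u\|,\|\nabla u\|)$ by Sobolev's inequality. As $u(1)\in L^1$, that proof gives
$$\|P_\lambda u(t)\|\lesssim\lambda^{3/2}+\lambda^{5/2}\int_1^t\big(\|u\|^2+\|\nabla u\|\big)ds\qquad(\lambda\le1).$$

The energy $F=\int\rho|u|^2$ satisfies $F'+2\|\nabla u\|^2\le0$, so $\int_1^t\|\nabla u\|\lesssim\sqrt t$. Choose $\lambda^2=c_1/t$ with a large constant $c_1$. For $t\ge c_1$ we get
$$F'+\frac2tF\le\frac Ct\Big(t^{-3/4}+t^{-5/4}\int_1^tF\,ds\Big)^2 .$$
From $F\lesssim1$ we deduce $F\lesssim t^{-1/2}$, and a second application gives $F\lesssim t^{-3/2}$. Hence $\int_T^{2T}\|\nabla u\|\,dt\lesssim T^{-1/4}$. Since $|h_j'|+|\omega_j|\lesssim\|\nabla u\|$, dyadic summation finishes the proof. ∎

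## Appendix

**Lemma A.** *Let $N=1$, and let the body be homogeneous and simply connected, with smooth boundary. Let $\alpha\in\mathbb R$, and let $u_1$ be solenoidal and rigid on the body, with $u_1-W(1)\in H^1$. Then there is an energy solution with $u(1)=u_1$.*

*Proof.* The field $Z^n(t)=W(t)-W(t+n)$ has finite energy and satisfies $\mathcal R=0$. Let $u^n$ be the strong solution of [CT] with datum $u_1-(1+B)W(1+n)\in H^1$. Put $\varphi^n=(1+B)Z^n$ and $y^n=u^n-\varphi^n$. On bounded time intervals, Lemma 2.3 with zero circulation bounds $y^n$ in $L^\infty L^2\cap L^2H^1$, uniformly in $n$. Hence $(h^n,\theta^n)$ is bounded in $W^{1,\infty}$.

We omit the index $n$ in the following definitions. Let $\Pi(t)$ be the push-forward of vector fields by the area preserving map
$$x\mapsto h(t)+e^{i\theta(t)\chi(|x|/r_*)}x .$$
Let $\mathcal V$ be the space of solenoidal $H^1$ fields which are rigid on $S_1^0$, and let $\mathcal H$ be its closure in $L^2$. Put $Y=\Pi^{-1}y$, and define $A(t)$ on $\mathcal H$ by $\langle A\Phi,\Psi\rangle=\int\rho\,\Pi\Phi\cdot\Pi\Psi$. This operator is positive definite and depends smoothly on $\theta$ alone. For $\Psi\in\mathcal V$, the momentum equation reads
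$$
\frac d{dt}\langle AY,\Psi\rangle=\langle\rho y,(\partial_t+u\cdot\nabla)\Pi\Psi\rangle-\langle\nabla u,\nabla\Pi\Psi\rangle-\langle\rho(\partial_t+u\cdot\nabla)\varphi,\Pi\Psi\rangle.\tag{A.1}
$$

By Ladyzhenskaya's inequality, $(A^nY^n)'$ is bounded in $L^2_{\rm loc}(\mathcal V')$. Along a subsequence, $(h^n,\theta^n)$ therefore converges locally uniformly, and $Y^n(t)$ converges weakly in $\mathcal H$ for every $t$. By the $L^2H^1$ bound and Rellich's theorem, $Y^n$ converges strongly in $L^2_{\rm loc}$ of space-time. In particular the velocities of the body converge in $L^2_{\rm loc}$. We may thus pass to the limit in (A.1), with $\varphi=(1+B)W$. Taking $\Psi(t)=\Pi(t)^{-1}\psi(t)$ gives (1.3).

The limit satisfies $Y\in L^2_{\rm loc}(\mathcal V)$ and $(AY)'\in L^2_{\rm loc}(\mathcal V')$, with $A$ locally Lipschitz. Under these conditions $\langle AY,Y\rangle$ is absolutely continuous up to $t=1$, with derivative $2\langle(AY)',Y\rangle-\langle A'Y,Y\rangle$ (see [Sh, §III.3]). The transport equation for $\rho$ gives
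$$\langle A'\Psi,\Psi\rangle=2\langle\rho\,\Pi\Psi,(\partial_t+u\cdot\nabla)\Pi\Psi\rangle .$$
The first term on the right of (A.1) therefore cancels, and (1.4) holds with equality. ∎
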